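\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage[inline]{enumitem}

\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}
\newcommand\key[1]{\emph{#1}}
\newcommand\eps{\varepsilon}
\newcommand\R{\mathcal{R}}
\newcommand\K{\mathcal{K}}
\newcommand\B{\mathcal{B}}
\newcommand\cN{\mathcal{N}}
\newcommand\cS{\mathcal{S}}
\newcommand\cO{\mathcal{O}}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{stability}{Stability Theorem}
\newtheorem*{hyperbolicity}{Hyperbolicity Theorem}
\newtheorem*{rigidity}{Rigidity Theorem}
\newtheorem*{universality}{Universality Theorem}
\newtheorem*{convexity}{Convexity Lemma}
\newtheorem*{cone}{Cone Lemma}
\newtheorem*{apriori}{A Priori Bounds}
\newtheorem*{realbounds}{Real Bounds}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\title[Stability of period doubling renormalization]{Stability of period
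doubling renormalization for real critical exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The universality conjecture of Feigenbaum and Coullet--Tresser concerns
critical points of any real order $\alpha>1$, and real orders are the ones
that occur in Lorenz flows. Existing proofs cover the even integers,
together with small neighborhoods of these and of~$1$. We prove the
conjecture for period doubling on the whole interval $1<\alpha\le2$.
Renormalization has a unique fixed point, which is hyperbolic with one
unstable direction and attracts every infinitely renormalizable map
exponentially fast. Rigidity and parameter universality follow. All
estimates are made on the real line and by hand.
\end{abstract}

\maketitle

\section{Introduction}

Renormalization explains why systems with little else in common share their
small scale geometry. The explanation has three parts:
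\begin{enumerate*}[label=(\alph*)]
\item the renormalization operator has a fixed point,\label{pa}
\item the fixed point is hyperbolic, with no more unstable directions than
topology requires, and\label{pb}
\item every system with the right combinatorics converges to it.\label{pc}
\end{enumerate*}
Feigenbaum \cite{F78} and Coullet and Tresser \cite{CT78} proposed this
picture for period doubling of unimodal maps. The only feature of a map that
should survive renormalization is its critical exponent $\alpha$, and the
picture is expected to hold for every real $\alpha>1$.

Real exponents cannot be avoided in Lorenz dynamics, where $\alpha$ is a
ratio of eigenvalues at a saddle. A symmetric Lorenz map is a unimodal map
with one branch turned over, and period doubling then becomes the cascade of
homoclinic bifurcations of \cite{ACT81}. Martens and Winckler \cite{MW16}
discovered that \ref{pb} and \ref{pc} both fail for Lorenz maps of long
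monotone type. Stability of renormalization inside a topological class is
therefore not a general principle. For real exponents it has remained open
even for period doubling, the classical case against which their instability
is measured.

Part \ref{pa} is known for all $\alpha>1$, by Epstein \cite{E86,E89} and
Martens \cite{M98}. Part \ref{pb} was proved by Collet, Eckmann and Lanford
\cite{CEL80} for $\alpha$ sufficiently close to $1$, and by Lanford
\cite{L82}, with a computer, for $\alpha=2$. The theory of Sullivan, McMullen
and Lyubich \cite{S92,McM96,L99} gives the whole picture for even integers,
but it needs the map to be holomorphic at the critical point. Cruz and Smania
\cite{CS10} and Gorbovickis and Yampolsky \cite{GY18} perturbed it to
exponents sufficiently close to an even integer. Smania \cite{S26} has
recently proved monotonicity of entropy and density of hyperbolicity in the
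family $\abs x^\alpha+c$ for every $\alpha>1$. Those theorems concern the
direction across topological classes, whereas \ref{pb} and \ref{pc} require
contraction inside them.

In this paper we prove \ref{pb} and \ref{pc} for period doubling and every
$\alpha\in(1,2]$, that is, on the entire interval between the two classical
cases. To our knowledge this is the first proof for unimodal maps of
non-integer exponent which is not perturbative in~$\alpha$.

\subsection{Results}

Fix $\alpha\in(1,2]$. We consider maps $f(x)=F(\abs x^\alpha)$, where $F$ is
a $C^3$--diffeomorphism, and the period doubling operator $\R$ (see
\S\ref{prelim} for definitions). No condition is placed on the Schwarzian
derivative.

\begin{stability}
$\R$ has a unique fixed point $f_\star(x)=F_\star(\abs x^\alpha)$, and
$F_\star$ is analytic. If $f$ is infinitely renormalizable and
$\R^nf(x)=F_n(\abs x^\alpha)$, then there is $K<\infty$ such that
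$\norm{F_n-F_\star}_{C^3}\le K(0.99)^n$ for all $n$.
\end{stability}

\begin{hyperbolicity}
Near $f_\star$, $\R$ is an analytic operator on a Banach space of analytic
functions (see \S\ref{unstable}), and its derivative at $f_\star$ is compact.
The derivative has a simple eigenvalue $\delta>1$, and the rest of its
spectrum lies in the disk $\abs z\le0.99$.
\end{hyperbolicity}

These two theorems have the following consequences in phase space and in
parameter space.

\begin{rigidity}
The Cantor attractors of any two infinitely renormalizable maps are conjugate
by a $C^{1+\eta}$--diffeomorphism, where $\eta>0$ depends only on~$\alpha$.
\end{rigidity}

\begin{universality}
The family $1-a\abs x^\alpha$ has a period doubling cascade
$a_n\to a_\infty$. The map at $a_n$ is $n$ times renormalizable, its critical
point has period $2^{n+1}$, and $\delta^n(a_\infty-a_n)$ converges to a
finite nonzero limit. In particular $(a_n-a_{n-1})/(a_{n+1}-a_n)\to\delta$.
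\end{universality}

The Stability and Rigidity Theorems are proved in \S\ref{fixed} and the other
two in \S\ref{unstable}. In the language of \cite{MW16}, symmetric Lorenz
maps of type $(1,1)$ show neither coexistence nor dimensional discrepancy
when $\alpha\le2$.

We do not obtain the full conjecture. Our estimates use $\alpha\le2$
throughout, and they do not cover other combinatorics. Nor do they cover
Lorenz maps of type $(1,1)$ without symmetry, for which stability is
conjectured in \cite{W18}.

We close with a word on the proof. The nonlinearity of $F^{-1}$ is split into
its value at one point and the Schwarzian derivative. Renormalization
contracts the first because the contributions of the two intervals of the
cycle have opposite signs, and it contracts the second because these
contributions are squared. What remains is the feedback through the scaling
factor. We control it on an explicit set of maps with $F$ convex, and we show
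that every infinitely renormalizable map is driven into this set. The use of
inverse functions, their Herglotz property, and bounds on the scaling factor
of the type \eqref{gap} go back to Epstein \cite{E86,E89}. Nonlinearity
coordinates are used in \cite{M98,MW16}, invariant cones for the unstable
direction in \cite{EE90,MW16}, and the maps $\sigma_i$ below are the
presentation functions of \cite{F88}.

\section{Preliminaries}\label{prelim}

Here we define renormalization and express it in the coordinates used for the
rest of the paper. As in \cite{MW16}, a prime marks an object belonging to
the renormalization and $D$ is the derivative. Put
\[
\eps=1/\alpha,\qquad \theta=1-\eps,\qquad
\kappa=\tfrac12(1-\eps^2)=\theta-\tfrac12\theta^2 .
\]
Then $0<\theta\le\frac12\le\eps$ and $\frac34\theta\le\kappa\le\frac38$.

\subsection{Unimodal maps and symmetric Lorenz maps}

A \key{unimodal map} is a map $f(x)=F(\abs x^\alpha)$ of $[-1,1]$, where
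$F:[0,1]\to[-\lambda,1]$ is a decreasing $C^3$--diffeomorphism and
$0\le\lambda<1$. It is \key{renormalizable} iff $0<\lambda<f(\lambda)$ and
$0\le f^2(\lambda)<\lambda$. Its \key{renormalization}
\[
\R f(x)=-\lambda^{-1}f^2(\lambda x)
\]
is then a unimodal map, with $\lambda'=f^2(\lambda)/\lambda$. If $\R^nf$ is
renormalizable for all $n\ge0$, then $f$ is \key{infinitely renormalizable},
and its \key{Cantor attractor} is the closure of the critical orbit.

The \key{symmetric Lorenz map} associated with $f$ is
$x\mapsto-\operatorname{sgn}(x)f(x)$. Its second iterate on
$[-\lambda,\lambda]$, rescaled to $[-1,1]$, is the symmetric Lorenz map
associated with $\R f$. So $\R$ is also the renormalization of type $(1,1)$
of symmetric Lorenz maps.

\subsection{Renormalization of the inverse}

Let $U=F^{-1}$, so that $U(1)=0$ and $U(-\lambda)=1$. The inverse of the
right branch of $f$ is $g=U^\eps$. Define
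\[
p=-DU,\qquad r=\frac pU,\qquad \gamma=-Dg=\eps rg,\qquad
\nu=-D\log p,\qquad s=-D\nu-\tfrac12\nu^2 .
\]
Thus $s$ is the Schwarzian derivative of $U$, and $U$ is convex iff
$\nu\ge0$. The pair $(\lambda,\nu)$ determines $U$, while $r$ depends on
$\nu$ alone. We have
\begin{equation}\label{Dr}
Dr=r(r-\nu),\qquad D\gamma=\gamma(\theta r-\nu).
\end{equation}

Let $\sigma_0(x)=g(-\lambda x)$ and $\sigma_1(x)=-\lambda x$. The
renormalization is given by
\begin{equation}\label{RU}
U'=\lambda^{-\alpha}\,U\circ\sigma_0 ,
\end{equation}
and the chain rule turns this into
\begin{align}
\nu'(x)&=\lambda\,\cN(-\lambda x),
& \cN&=\theta r-\nu+\gamma\cdot\nu\circ g,\label{Rnu}\\
s'(x)&=\lambda^2\cS[s](-\lambda x),
& \cS[h]&=h+\kappa r^2+\gamma^2\cdot h\circ g.\label{Rs}
\end{align}
We use these formulas wherever their right-hand sides make sense, whether or
not $f$ is renormalizable. The new scaling factor $\lambda'$ is determined by
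$\Phi=0$, where
\begin{equation}\label{Phi}
\Phi(\lambda,\nu,\lambda')=\log U(b)-\alpha\log\lambda,
\qquad b=g(\lambda\lambda').
\end{equation}
Indeed, $f(b)=\lambda\lambda'$, and $\Phi=0$ says that $f(\lambda)=b$.

\section{Technical lemmas}\label{technical}

This section contains the estimates behind the contraction, ending with the
Cone Lemma. Decimals are exact numbers, and every bound has been rounded in
the safe direction.

\subsection{A fundamental lemma}

The first lemma says that renormalization pushes $U$ toward convexity while
keeping its nonlinearity close to that of $(1+\lambda x)^\eps$ or below it.
We write $t_+=\max\{t,0\}$.

\begin{convexity}
Let $0<\lambda\le\frac12$, let $s\ge0$ on $[-\lambda,1]$, and put
$m=(-\nu(1))_+$. Then
\begin{equation}\label{lower}
\nu'(1)\ge\lambda\Big(\frac\theta{1+\lambda}-\nu(-\lambda)
-m\big(\tfrac12\theta+\eps r(-\lambda)\big)\Big).
\end{equation}
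If $0\le y<1$ and $\nu(y)\ge0$, then
\begin{equation}\label{gamma}
\gamma(y)\le\eps\big(1+\tfrac12\nu(y)\big)(1-y)^{-\theta}(1+\lambda)^{-\eps}.
\end{equation}
If $-\frac12\le x\le0$ and $g(-\lambda x)\ge-\lambda x$, then
\begin{equation}\label{upper}
\nu'(x)\le\frac\lambda{1+\lambda x}
\Big(\theta+\max\big\{m,\ \tfrac12\nu(0)(\nu(0)-\theta)_+\big\}\Big).
\end{equation}
\end{convexity}

\begin{proof}
By Lemma~\ref{koebe}, $\nu$ is nonincreasing, so $\nu\ge-m$. Hence
$1/r(y)\le\int_0^{1-y}e^{mt}\,dt$. The inequality $t/(e^t-1)\ge1-t/2$,
together with \eqref{K1} for $z=1$, gives
\begin{equation}\label{r}
\frac1{1-y}-\frac m2\le r(y)\le\frac1{1-y}+\frac{\nu(y)}2 .
\end{equation}
Since $g(-\lambda)=1$, \eqref{lower} follows from \eqref{Rnu} and the left
inequality.

Let $y\ge0$ and $\nu(y)\ge0$. Then $U$ is convex on $[-\lambda,y]$, so
$1\ge U(y)(1+r(y)(y+\lambda))$ and
\[
\gamma(y)\le\eps r(y)\big(1+r(y)(y+\lambda)\big)^{-\eps}.
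\]
The right-hand side increases with $r(y)$. By \eqref{r} we may replace $r(y)$
by $c/(1-y)$, where $c=1+\frac12\nu(y)$. Using $c\ge1$ inside the parenthesis
gives \eqref{gamma}.

Finally let $y=-\lambda x\in[0,\lambda/2]$ and $g(y)\ge y$. Then
$\nu(g(y))\le\nu(y)$, so
\[
\cN(y)\le\frac\theta{1-y}+\big(\gamma(y)+\tfrac12\theta-1\big)\nu(y)
\]
by \eqref{r}. If $\nu(y)<0$, the last term is at most $m$. If $\nu(y)\ge0$,
then \eqref{gamma} gives $\gamma(y)\le\eps(1+\frac12\nu(y))$, because
$\theta\le\eps$ and $(1-y)(1+\lambda)\ge1$. The last term is then at most
$\frac12\nu(y)(\nu(y)-\theta)\le\frac12\nu(0)(\nu(0)-\theta)_+$.
\end{proof}

\subsection{Controlling the geometry}

Let $I=[-\frac37,1]$. Define $\K$ to be the set of $\nu\in C^1(I)$ such that
\[
0\le s\le\tfrac12\kappa\ \text{ on } I,\qquad \nu(1)\ge0,\qquad
\nu(x)\le\frac{3\theta}{7+3x}\ \text{ for } -\tfrac37\le x\le0,
\]
and let $\K^+\subset\K$ consist of those $\nu$ for which $s\in C^1(I)$ and
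$\abs{Ds}\le\frac12\kappa$. For the rest of this section
$0<\lambda\le\frac37$ and $\nu\in\K$, and
\[
Y=\sigma_1(I)=[-\lambda,\tfrac37\lambda]\subset[-\tfrac37,\tfrac9{49}].
\]

\begin{lemma}\label{geometry}
The following statements hold. None of them uses the upper bound on~$s$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $0\le\nu\le\frac{21}{40}\theta$ on $I$, and $\nu\le\frac37\theta$ on
$[0,1]$.
\item $p$ is nonincreasing, $p\le1.107p(0)$, $p(0)\le1.24p(1)$,
$U(0)\le1.12p(1)$, and $p(1)\ge0.58$.
\item $r$ is increasing, $r(y)\ge1/(1-y)\ge0.7$, $r(0)\le\frac{31}{28}$, and
$r\le\frac43$ on~$Y$.
\item $\frac12<U\le g\le1$ on $Y$.
\item $0.7\eps\le\gamma\le1/(1+\lambda)$ on $Y$. Hence $\lambda\gamma\le0.3$
and $\lambda\gamma^2\le\lambda\gamma/(1+\lambda)\le0.21$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (i) holds since $\nu$ is nonincreasing. Integrating the bounds on $\nu$
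gives $p\le(49/40)^{1/2}p(0)$ on $I$, and $p(x)\le e^{3(1-x)/14}p(1)$ on
$[0,1]$. Thus $U(0)\le\frac{14}3(e^{3/14}-1)p(1)$ and
$1=U(-\lambda)\le(1.12+\frac37\cdot1.107\cdot1.24)p(1)$, which proves (ii).
Item (iii) follows from \eqref{r} and \eqref{Dr}. Integrating \eqref{r} over
$Y$ gives
\[
-\log U\le\log\tfrac74+\tfrac12\cdot\tfrac{30}{49}\cdot\tfrac{21}{80}<\log2,
\]
and (iv) follows. By \eqref{Dr}, (i) and (iii), $\gamma$ is increasing. At
the left end of $Y$ it equals $\eps r(-\lambda)$. At the right end
\eqref{gamma} gives
\[
(1+\lambda)\gamma\le(1-\theta)(1+\tfrac3{14}\theta)(\tfrac74)^\theta
\le\exp\big\{\theta(-1+\tfrac3{14}+\log\tfrac74)\big\}\le1.\qedhere
\]
\end{proof}

Let $h\in C^1(I)$ satisfy $0\le h\le\frac12\kappa$ and
$\abs{Dh}\le\frac12\kappa$. By \eqref{Dr} we have $0\le Dr\le r^2$ and
$0\le D\gamma\le\frac12\gamma r$. So on $Y$
\begin{align*}
\lambda\cS[h]&\le\big(\tfrac3{14}+\tfrac37r^2+0.105\big)\kappa,\\
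\lambda^2\abs{D\cS[h]}&\le
\big(\tfrac9{98}+\tfrac{18}{49}r^3+0.045r+0.0315\big)\kappa,
\end{align*}
where the first line does not involve $Dh$. Inserting $r\le\frac43$ and
$r\le\frac{31}{28}$, respectively, we get
\begin{equation}\label{Sbounds}
\begin{aligned}
\lambda\cS[h]&\le1.082\kappa,&\lambda^2\abs{D\cS[h]}&\le1.055\kappa
&&\text{on } Y,\\
\lambda\cS[h]&\le0.845\kappa,&\lambda^2\abs{D\cS[h]}&\le0.672\kappa
&&\text{on } [-\lambda,0].
\end{aligned}
\end{equation}
Since $\frac9{49}+0.09<0.28$, all continuous $h_1,h_2$ satisfy
\begin{equation}\label{transport}
\lambda^2\abs[\big]{\cS[h_1]-\cS[h_2]}\le0.28\sup_I\abs{h_1-h_2}
\quad\text{on } Y.
\end{equation}

\begin{lemma}[Invariance]\label{invariance}
We have $\nu'\in\K$. If $\nu\in\K^+$, then $\nu'\in\K^+$.
\end{lemma}

\begin{proof}
Apply the Convexity Lemma with $m=0$, $\nu(0)\le\theta$ and
$\nu(-\lambda)\le0.7\theta$, noting that $g>\frac12$ on~$Y$. This gives the
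bounds on $\nu'$. The bounds on $s'$ and $Ds'$ follow from \eqref{Sbounds},
as $\frac37\cdot1.082<\frac12$.
\end{proof}

\subsection{Controlling variations}

A \key{variation} of $(\lambda,\nu)$ is a pair
$(\dot\lambda,\dot\nu)\in\mathbb R\times C^1(I)$. A dot denotes the
derivative of any quantity in this direction, with its argument held fixed.
We measure $\dot\nu$ by
\[
N=\max\Big\{\abs{\dot\nu(0)},\ \sup_I\abs{\dot s}\Big\}.
\]

\begin{lemma}\label{rdot}
For $0\le x\le1$,
\begin{equation}\label{split}
\abs[\Big]{\dot\nu(x)-\frac{p(x)}{p(0)}\dot\nu(0)}\le Nx,\qquad
\abs[\big]{\dot r(0)-\tfrac12\dot\nu(0)}\le0.185N.
\end{equation}
The function $R$ on $(0,1]$ defined by $R\circ U=\dot r/p$ has Lipschitz
constant at most $N/(3p(1)^2)$. On~$Y$,
\begin{equation}\label{gdot}
r\abs{\dot r}\le1.15N,\qquad
\abs{\dot g/g}\le0.6N+\abs{\dot\lambda}/(1+\lambda).
\end{equation}
\end{lemma}

\begin{proof}
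From $\dot s=-D\dot\nu-\nu\dot\nu$ and $Dp=-\nu p$ we get
$D(\dot\nu/p)=-\dot s/p$. This gives the first inequality, because $p$ is
nonincreasing. Differentiating
$1/r(y)=\int_y^1\exp(-\int_y^z\nu)\,dz$ gives
\begin{equation}\label{rformula}
\dot r(y)=\frac{p(y)}{U(y)^2}\int_y^1U\dot\nu .
\end{equation}
At $y=0$ the part $\dot\nu(0)p/p(0)$ of $\dot\nu$ contributes exactly
$\frac12\dot\nu(0)$. By convexity $U(x)\le(1-x)U(0)$ on $[0,1]$, so the rest
contributes at most $r(0)N/6\le0.185N$.

Define $Q$ by $Q\circ U=\dot\nu/p$. Then $DQ\circ U=\dot s/p^2$, and
\eqref{rformula} reads $R(w)=\int_0^1tQ(tw)\,dt$. This gives the Lipschitz
bound. Consequently
\[
\abs{\dot r(y)}\le0.685N\,\frac{p(y)}{p(0)}
+N\,\frac{p(y)\abs{U(y)-U(0)}}{3p(1)^2}.
\]
By Lemma~\ref{geometry}(ii) this is at most $0.78N$ on $[0,\frac37\lambda]$
and at most $1.03N$ on $[-\lambda,0]$. Hence $r\abs{\dot r}\le1.15N$ and
$\int_Y\abs{\dot r}\le0.6N$. Finally $\log g(y)=-\eps\int_{-\lambda}^yr$, so
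$\dot g/g=-\eps\int_{-\lambda}^y\dot r-\gamma(-\lambda)\dot\lambda$.
\end{proof}

The next lemma bounds the effect of a variation on the nonlinearity of the
renormalization.

\begin{lemma}\label{forward}
The variation of $\nu'(0)$ has modulus at most
$0.65N+1.5\kappa\abs{\dot\lambda}$. If $h$ is a fixed function as in
\eqref{Sbounds} and $x\in I$, then the variation of
$\lambda^2\cS[h](-\lambda x)$ has modulus at most
$0.21N+2.72\kappa\abs{\dot\lambda}$.
\end{lemma}

\begin{proof}
The variation of $\nu'(0)$ is $\lambda\dot\cN(0)+\dot\lambda\cN(0)$. Here
$0\le\cN(0)\le\theta$, by Lemma~\ref{invariance} and \eqref{upper}. With $r$,
$g$ and $\gamma$ evaluated at $0$,
\[
\dot\cN(0)=\big[\theta\dot r-\dot\nu(0)+\gamma\dot\nu(g)\big]
+\gamma\nu(g)\frac{\dot r}r
+\gamma\big(\nu(g)+gD\nu(g)\big)\frac{\dot g}g .
\]
By \eqref{split} the square bracket differs by at most
$(0.185\theta+\gamma)N$ from
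\[
\Big(-1+\frac\theta2+\gamma\frac{p(g)}{p(0)}\Big)\dot\nu(0).
\]
Lemma~\ref{geometry} gives $\frac12\eps\le\gamma p(g)/p(0)\le1$, so the
coefficient of $\dot\nu(0)$ lies in $[-\frac12,\frac14]$. This is the
cancellation mentioned in the introduction. The terms $\nu(g)$ and
$gD\nu(g)$ have opposite signs, so
\[
\abs{\nu(g)+gD\nu(g)}
\le\max\{\tfrac37\theta,\ \tfrac12\kappa+\tfrac9{98}\theta^2\}
\le\tfrac12\theta .
\]
Altogether the variation of $\nu'(0)$ is at most
\[
\big(\tfrac3{14}+0.04+0.3+0.3\cdot\tfrac3{14}\cdot0.685
+0.3\cdot\tfrac14\cdot0.6\big)N+1.105\,\theta\abs{\dot\lambda}.
\]
The first claim follows, since $\theta\le\frac43\kappa$.

Put $y=-\lambda x$. The variation of $\lambda^2\cS[h](y)$ is
\[
2\lambda^2\big(\kappa+\eps^2g^2h(g)\big)r\dot r
+\lambda^2\gamma^2\big(2h(g)+gDh(g)\big)\frac{\dot g}g
+\lambda\big(2\cS[h]+yD\cS[h]\big)\dot\lambda .
\]
Since $\kappa(1+\frac12\eps^2)\le\frac{27}{64}$, the first term is at most
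$2\cdot\frac9{49}\cdot\frac{27}{64}\cdot1.15N\le0.179N$. The second is at
most $\frac32\kappa(0.09\cdot0.6N+0.063\abs{\dot\lambda})
\le0.031N+0.095\kappa\abs{\dot\lambda}$. For the third use \eqref{Sbounds},
separately for $0\le y\le\frac37\lambda$ and for $-\lambda\le y\le0$. It is
at most
\[
\max\{2\cdot1.082+\tfrac37\cdot1.055,\ 2\cdot0.845+0.672\}\,
\kappa\abs{\dot\lambda}\le2.62\kappa\abs{\dot\lambda}.\qedhere
\]
\end{proof}

\subsection{Controlling the scaling factor}

We now turn to the equation $\Phi=0$. In the following lemma $\lambda'$ is an
independent variable, and $\Phi$ is not assumed to vanish. Set $q=0.99$ and
$\lambda_{\min}=6^{-1/(\alpha-1)}$.

\begin{lemma}\label{backward}
Let $0\le\lambda'\le\frac37$. Then
$\dot\Phi=J-G\dot\lambda+H\dot\lambda'$, where $J$ is linear in $\dot\nu$ and
\[
\abs J\le0.61N,\qquad H\ge\lambda,\qquad
H+3.5\kappa\le qG,\qquad G\le\alpha/\lambda+2 .
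\]
Moreover $\Phi>0$ if $\lambda\le\lambda_{\min}$, and $\Phi<0$ if
$\lambda=\frac37$.
\end{lemma}

\begin{proof}
Let $y=\lambda\lambda'$, $\beta=U(y)=b^\alpha$,
$r_0=r(-\lambda)=p(-\lambda)$ and $P=\eps b\,r(b)$. Note that
$b\ge\beta>\frac12$. Differentiating
$\Phi=-\int_{-\lambda}^br-\alpha\log\lambda$ and
$\log b=-\eps\int_{-\lambda}^yr$ gives
\[
J=P\int_{-\lambda}^y\dot r-\int_{-\lambda}^b\dot r,\qquad
G=\frac\alpha\lambda+r_0-P\big(r_0+\lambda'r(y)\big),\qquad
H=P\lambda r(y).
\]
The function $\psi(t)=t/(e^t-1)$ has derivative in $[-\frac12,0]$ for $t>0$.
With $\ell=-\log\beta$ we have $\eps b/(1-b)=\psi(\eps\ell)/\ell$ and
$\beta/(1-\beta)=\psi(\ell)/\ell$. Together with \eqref{r} this shows that
\[
P=\frac\beta{1-\beta}+\omega,\qquad
0\le\omega\le\tfrac12\theta+\tfrac3{14}\theta=\tfrac57\theta .
\]
In particular $P\ge1$. This gives the lower bound on $H$ and the upper bound
on~$G$.

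Next we compare $G$ with $H$. Substituting for $P$,
\begin{align*}
G&=\frac\alpha\lambda+(2-\omega)r_0-\frac{r_0+\lambda'p(y)}{1-\beta}
-\omega\lambda'r(y),\\
H&=\frac{\lambda p(y)}{1-\beta}+\omega\lambda r(y)
\le\frac1{1+\lambda'}+\tfrac47\omega\le1.21,
\end{align*}
where we used $1-\beta\ge p(y)\lambda(1+\lambda')$. By \eqref{K1},
$r_0\le(\frac1\lambda+\frac{21}{80}\theta)(1-U(0))$, and by convexity
$\lambda'p(y)\le(U(0)-\beta)/\lambda$. So the fraction with denominator
$1-\beta$ in $G$ is at most $\frac1\lambda+\frac{21}{80}\theta$. Also
$1/(1+\lambda')+\omega\lambda'r(y)\le1$, because $\omega r(y)<0.7$. Using
$r_0\ge0.7$ we obtain
\[
G-H\ge\tfrac73(\alpha-1)+0.4-\tfrac{21}{80}\theta-(0.7+\tfrac47)\omega
\ge\tfrac73(\alpha-1)+0.4-1.171\theta .
\]
As $\alpha-1\ge\theta+\theta^2$, it follows that
\[
G-H-3.5\kappa\ge0.4-2.34\theta+4\theta^2\ge0.05 .
\]
Since $H+3.5\kappa\le2.53$, this proves $H+3.5\kappa\le qG$.

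Now we bound $J$. From $\eps(1-\beta)\le1-b\le1-\beta$ and convexity,
\begin{equation}\label{Ub}
0.29(1-\beta)\le p(1)(1-b)\le U(b)\le1-\beta .
\end{equation}
In the variable $w=U$ we have $J=(P-1)\int_\beta^1R-\int_{U(b)}^\beta R$. Let
$w_0=U(0)\in[\beta,1]$. If $R$ is replaced by the constant $R(w_0)$, then $J$
becomes
\[
\big((\omega-1)(1-\beta)+U(b)\big)R(w_0).
\]
By \eqref{Ub} the first factor has modulus at most $0.71(1-\beta)$. Moreover
$1-\beta\le(\frac37\cdot1.107+\frac9{49})p(0)\le0.66p(0)$ and
$\abs{R(w_0)}\le0.685N/p(0)$. So this expression has modulus at most
$0.321N$. By Lemma~\ref{rdot} the error made in the replacement is at most
\[
\frac N{6p(1)^2}\big((P-1)(1-\beta)^2+w_0^2\big)
\le\frac N6\Big(\frac{0.153}{0.58^2}+1.12^2\Big)\le0.285N .
\]
Here we used that
$(P-1)(1-\beta)^2=(1-\beta)-(2-\omega)(1-\beta)^2\le1/(8-4\omega)\le0.153$.
Hence $\abs J\le0.61N$.

It remains to determine the signs. Since $1-\beta\ge0.58\lambda$, \eqref{Ub}
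gives $U(b)>\lambda/6$. So $\Phi>0$ for $\lambda\le\lambda_{\min}$. If
$\Phi\ge0$, then by convexity
\[
\Big(\frac\lambda b\Big)^2\le\Big(\frac\lambda b\Big)^\alpha
\le\frac{U(b)}{U(y)}\le\frac{1-b}{1-y},
\]
so $\lambda^2(1-y)\le b^2(1-b)\le\frac4{27}$. This is impossible for
$\lambda=\frac37$, because $\frac9{49}\cdot\frac{40}{49}>\frac4{27}$.
\end{proof}

The preceding lemmas combine into a pair of cone conditions. For two pairs
$(\lambda,\nu)$ and $(\tilde\lambda,\tilde\nu)$ put
\[
N=\max\Big\{\abs{\nu(0)-\tilde\nu(0)},\ \sup_I\abs{s-\tilde s}\Big\},\qquad
E=5.7\kappa\abs{\lambda-\tilde\lambda}.
\]
For a variation put $E=5.7\kappa\abs{\dot\lambda}$. Let $N'$ and $E'$ be the
same quantities after renormalization.

\begin{cone}
Let $\lambda,\tilde\lambda\in(0,\frac37]$, $\nu\in\K$, $\tilde\nu\in\K^+$ and
$\lambda',\tilde\lambda'\in[0,\frac37]$, and assume that
$\Phi(\lambda,\nu,\lambda')=\Phi(\tilde\lambda,\tilde\nu,\tilde\lambda')=0$.
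Then
\begin{equation}\label{cones}
N'\le q\max\{N,E\},\qquad E\le q\max\{N,E'\}.
\end{equation}
The same inequalities hold for every variation of
$(\tilde\lambda,\tilde\nu,\tilde\lambda')$ with $\dot\Phi=0$.
\end{cone}

\begin{proof}
Interpolate $\lambda$, $\lambda'$, $\nu(0)$ and $s$ linearly between the two
triples, with parameter $t\in[0,1]$, and let $\nu_t$ solve
$D\nu_t=-s_t-\frac12\nu_t^2$. We first check that $\nu_t\in\K$. The linear
interpolation $\bar\nu_t$ of $\nu$ and $\tilde\nu$ satisfies
$D\bar\nu_t\le-s_t-\frac12\bar\nu_t^2$ and agrees with $\nu_t$ at $0$. By
comparison, $\bar\nu_t\le\nu_t\le\nu_t(0)$ to the right of $0$, and
$\nu_t(0)\le\nu_t\le\bar\nu_t$ to the left. So $\nu_t$ exists on $I$ and lies
in $\K$. The velocity of this path is a variation whose $N$ and $E$ are those
of the two given pairs.

Integrate Lemma~\ref{forward} along the path with $h=\tilde s$, and then use
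\eqref{transport} to replace $\tilde s$ by $s$. The result is
\[
\abs{\nu'(0)-\tilde\nu'(0)}\le0.65N+\frac{1.5}{5.7}E,\qquad
\abs{s'-\tilde s'}\le0.49N+\frac{2.72}{5.7}E,
\]
which gives the first inequality. Next integrate Lemma~\ref{backward}. If
$\bar G$ and $\bar H$ are the averages of $G$ and $H$ along the path, then
$\bar GE\le3.5\kappa N+\bar HE'$, because $5.7\cdot0.61<3.5$. The second
inequality follows. The proof for variations is the same without the
integration.
\end{proof}

\section{Applications}\label{applications}

We now show that the set on which the Cone Lemma holds absorbs every
infinitely renormalizable map. Objects belonging to $f_n=\R^nf$ carry the
index $n$, and $I_n=[-\lambda_n,1]$. From here on $K$ stands for constants
which may change from line to line.

\begin{apriori}
Let $f$ be infinitely renormalizable. For all large $n$ we have
$\lambda_n\le\frac37$, and $U_n$ extends to $I$ in such a way that
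$\nu_n\in\K$ and \eqref{RU} holds on~$I$.
\end{apriori}

\begin{proof}
\textit{Step 1.} We show that $s_n>0$ on $I_n$ for large $n$.

Up to a constant factor, $U_n$ equals
$U_0\circ\sigma_{0,0}\circ\dots\circ\sigma_{n-1,0}$. By the Real Bounds (see
the appendix) there is $c>0$ such that $r_n\ge p_n\ge c$ on $I_n$ for all
$n$. Since
\[
\lambda_n^\alpha=U_n(b_n)\ge c(1-b_n)\ge c\eps(1-b_n^\alpha)
\ge c^2\eps\lambda_n,
\]
the $\lambda_n$ are bounded away from zero. Iterating \eqref{Rs} gives
\[
s_n\ge\kappa c^2\lambda_{n-1}^2
-\sup\abs{s_0}\sum
\big(D(\sigma_{0,i_0}\circ\dots\circ\sigma_{n-1,i_{n-1}})\big)^2,
\]
where the sum runs over all $2^n$ compositions. Their images are disjoint, so
the sum tends to zero by the Real Bounds. After replacing $f$ by a
renormalization we may therefore assume that $s_0>0$.

\smallskip\noindent\textit{Step 2.} We extend $U_n$.

Extend $U_0$ to an open interval $(-A_0,B_0)\supset I_0$, keeping $s_0\ge0$.
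Define $U_{n+1}$ by \eqref{RU} on the interval $(-A_{n+1},B_{n+1})$ of those
$x$ for which $-\lambda_nx\in(-A_n,1)$ and $g_n(-\lambda_nx)<B_n$. Then
$s_n\ge0$ on the extended domain, by \eqref{Rs}. We claim that for large $n$
\begin{equation}\label{AB}
A_n=\frac1{\lambda_{n-1}},\qquad B_n=\frac1{\lambda_{n-1}\lambda_{n-2}} .
\end{equation}
The first equality holds for all $n\ge1$. On $(-A_n,1]$ we have
$g_n(y)=\lambda_{n-1}^{-1}g_{n-1}(g_{n-1}(-\lambda_{n-1}y))$. This formula
involves no extension, so $g_n$ is an inverse branch of the rescaled iterate
$f^{2^n}$. It also shows that $\sup g_n<A_n$. If $B_n\ge\sup g_n$ for one
$n\ge1$, then $B_{n+1}=A_n/\lambda_n\ge A_{n+1}$, and \eqref{AB} follows by
induction.

Otherwise $\sigma_{n,0}$ maps $[1,B_{n+1})$ onto $[1,B_n)$ for all $n\ge1$.
Then all iterates of $f$ are injective on the interval $-\lambda_0[1,B_1)$.
Its endpoint $f^2(0)$ is not asymptotic to a periodic orbit, so this interval
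is wandering \cite[Lemma~II.3.1]{dMvS93}. This contradicts the Real Bounds.

\smallskip\noindent\textit{Step 3.} We show that $L=\limsup\lambda_n$ is less
than $\frac12$.

Let $n$ be large, $\lambda=\lambda_n$, and
$\lambda_{n-1}\lambda_{n-2}\le T<1$. Since $b_n>\lambda$, \eqref{K3} gives
\[
\lambda^2\le\lambda^\alpha=U_n(b_n)\le\frac{U_n(\lambda)}{U_n(-\lambda)}
\le\frac{(1-\lambda)(1+T\lambda)}{(1+\lambda)(1-T\lambda)} .
\]
For $T=\lambda^2$ this reduces to $(\lambda^2+1)(\lambda^2+\lambda-1)\le0$,
which forces $\lambda<0.62$. Hence
$\lambda_n\le\max\{0.62,\lambda_{n-1},\lambda_{n-2}\}$ and $L<1$. Letting
$\lambda_n\to L$ along a subsequence, and then $T\downarrow L^2$, gives
$L<0.62$.

Apply \eqref{K3} again, now to the points $y=\lambda_n\lambda_{n+1}$ and
$b_n$. Since $U_n(b_n)/U_n(y)\ge(\lambda/b_n)^2$ and
$b_n^2(1-b_n)\le\frac4{27}$, we get
\begin{equation}\label{gap}
\lambda_n^2(1-y)(1-T)\le\tfrac4{27}(1-Ty).
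\end{equation}
Any $T\in(L^2,1)$ is admissible for large $n$, and then $y\le T$, so that
$(1-Ty)/(1-y)\le1+T$. In the limit $L^2(1-L^2)/(1+L^2)\le\frac4{27}$. The
function $u(1-u)/(1+u)$ increases on $[0,0.4]$ and equals
$\frac3{20}>\frac4{27}$ at $u=\frac14$. So $L<\frac12$.

\smallskip\noindent\textit{Step 4.} We show that $U_n$ becomes convex.

Fix $L_0\in(L,\frac12)$. For large $n$ we have $\lambda_n\le L_0$ and
$A_n>2$, so $\nu_n(x)\le2/(2+x)$ by \eqref{K2}. Let $m_n=(-\nu_n(1))_+$, and
let $t_n\in[0,2]$ be the smallest nonnegative number such that
$\nu_n(x)\le(\theta+t_n)/(2+x)$ on $[-\frac12,0]$. Then
$\nu_n(0)\le\min\{1,\frac12(\theta+t_n)\}$, and
$\lambda_nr_n(-\lambda_n)\le\frac23$ by \eqref{r}. Renormalizability gives
$g_n(y)>y$ for $y\le\lambda_n$. The Convexity Lemma now yields
\[
t_{n+1}\le\max\{m_n,\tfrac14t_n\},\qquad
m_{n+1}\le\frac{L_0}{2-L_0}\,t_n+\tfrac23m_n .
\]
The upper limits $\bar t$ and $\bar m$ are therefore finite, and they satisfy
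$\bar t\le\bar m\le3L_0\bar t/(2-L_0)$. As $L_0<\frac12$, both vanish.

It follows that the parenthesis in \eqref{lower} is at least
$\theta(\frac23-\frac1{2-L_0})-o(1)$, which is eventually positive. So for
large $n$ we have $m_n=0$ and $\nu_n(0)\le\theta$, and \eqref{upper} gives
\begin{equation}\label{sharp}
\nu_{n+1}(x)\le\frac{\theta\lambda_n}{1+\lambda_nx},\qquad-\tfrac12\le x\le0 .
\end{equation}

\smallskip\noindent\textit{Step 5.} We conclude.

Now that $U_n$ is convex, \eqref{gap} holds with $T=0$. Thus
$L^2(1-L^2)\le\frac4{27}$, and $L<\frac12$ forces $L<\frac37$. By
\eqref{sharp}, $\nu_n$ eventually satisfies every condition defining $\K$,
except perhaps $s_n\le\frac12\kappa$. This is enough for
Lemma~\ref{geometry}, so \eqref{Rs} gives
\[
\sup_Is_{n+1}\le0.28\sup_Is_n+\tfrac{16}{49}\kappa .
\]
Hence $\limsup_n\sup_Is_n<\frac12\kappa$.
\end{proof}

\section{The fixed point}\label{fixed}

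In this section we construct $f_\star$ from the family $1-a\abs x^\alpha$ and
prove the Stability and Rigidity Theorems.

By an \key{orbit} we mean a finite or infinite sequence
$(\lambda_k,\nu_k)\in[0,\frac37]\times\K$, $k\ge0$, such that $\lambda_k>0$,
$\nu_{k+1}=\nu_k'$ and $\Phi(\lambda_k,\nu_k,\lambda_{k+1})=0$ whenever $k$
is not the last index. Since $b_k>\frac12>\lambda_k$, the corresponding
unimodal maps are successive renormalizations. By Lemma~\ref{backward},
$\lambda_k\ge\lambda_{\min}$ except possibly at the last index. The
distances between two orbits at time $k$ are denoted by $N_k$ and $E_k$. Both
are less than~$1$.

\begin{lemma}[Dichotomy]\label{dichotomy}
Consider two orbits of equal length, one of which lies in $\K^+$. If
$E_k>N_k$, then $E_{k+1}>N_{k+1}$ and $E_k\le qE_{k+1}$. If the orbits are
infinite, or end with the same value of $\lambda$, then $E_k\le N_k\le q^k$
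for all~$k$.
\end{lemma}

\begin{proof}
The first statement is immediate from \eqref{cones}. Under the hypotheses of
the second it rules out $E_k>N_k$. Then \eqref{cones} gives
$N_{k+1}\le qN_k$.
\end{proof}

The map $1-a\abs x^\alpha$ has $\lambda=a-1$ and $\nu=0\in\K^+$.

\begin{proposition}\label{cascade}
For every $n\ge0$ there is a unique orbit $(\lambda^n_k,\nu^n_k)_{k=0}^n$
with $\nu^n_0=0$ and $\lambda^n_n=0$. As $n\to\infty$ these converge to an
infinite orbit $(\lambda^\infty_k,\nu^\infty_k)$. As $k\to\infty$ the latter
converges to a fixed point $(\lambda_\star,\nu_\star)$, with $\nu_\star$
analytic and in~$\K^+$.
\end{proposition}

\begin{proof}
By Lemma~\ref{backward} the equation $\Phi(\lambda,\nu,\lambda')=0$ has a
unique solution $\lambda=\Psi(\nu,\lambda')$ in $[\lambda_{\min},\frac37]$,
and $\Psi$ is continuous. Given
$(\lambda_0,\dots,\lambda_{n-1})\in[\lambda_{\min},\frac37]^n$, put
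$\lambda_n=0$ and $\nu_0=0$, and define $\nu_k\in\K^+$ by \eqref{Rnu}. The
map $(\lambda_k)_{k<n}\mapsto(\Psi(\nu_k,\lambda_{k+1}))_{k<n}$ has a fixed
point by Brouwer's theorem, and this is the required orbit.

Two distinct orbits with $\nu_0=0$ have $E_0>N_0$. If both exist up to time
$n$, then Lemma~\ref{dichotomy} gives
\begin{equation}\label{shadow}
N_k<E_k\le q^{n-k}E_n,\qquad 0\le k\le n .
\end{equation}
This proves uniqueness, and convergence as $n\to\infty$. Now apply
Lemma~\ref{dichotomy} to the infinite orbit and its shift. It shows that
$(\lambda_k^\infty,\nu_k^\infty)$ is a Cauchy sequence in
$\mathbb R\times C^1(I)$. The limit is a fixed point by continuity.

For all these orbits $U_0$ is affine. So Step~2 of \S\ref{applications}
applies with $A_0=B_0=B_1=\infty$, and $A_k,B_k\ge\frac73$ for every $k$. By
induction on \eqref{RU}, each $-U_k^n$ extends holomorphically to
\[
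\Omega_0=\mathbb C\setminus\{x\in\mathbb R\mid\abs x\ge\tfrac73\}
\]
and maps the upper half-plane into itself. Since $U^n_k(1)=0$ and
$0<U^n_k(0)\le1$, the family $\{U_k^n\mid k\le n\le\infty\}$ is locally
bounded on $\Omega_0$. By Vitali's theorem $U_k^\infty\to U_\star$ locally
uniformly on $\Omega_0$. Hence $\nu_\star$ is analytic and lies in~$\K^+$.
\end{proof}

\begin{proof}[Proof of the Stability Theorem]
By the A Priori Bounds, the renormalizations of $f$ form an orbit from some
time on. Compare it with the constant orbit $(\lambda_\star,\nu_\star)$ using
Lemma~\ref{dichotomy}. This gives $\norm{U_n-U_\star}_{C^3(I)}\le Kq^n$. The
same bound follows for the inverses, since $U_\star$ is analytic. Every fixed
point is infinitely renormalizable, so $f_\star$ is the only one.
\end{proof}

\begin{proof}[Proof of the Rigidity Theorem]
It suffices to compare $f$ with $f_\star$. The attractor $\cO_n$ of $f_n$ is
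the disjoint union of $\sigma_{n,0}(\cO_{n+1})$ and
$\sigma_{n,1}(\cO_{n+1})$, and
\[
f_n\circ\sigma_{n,0}=\sigma_{n,1},\qquad
f_n\circ\sigma_{n,1}=\sigma_{n,0}\circ f_{n+1}.
\]
For large $n$ we have
$\frac13\lambda_{\min}\le\abs{D\sigma_{n,i}}\le\frac37$, the two pieces of
$\cO_n$ are at least $\frac12-\frac9{49}$ apart, and
$\norm{\sigma_{n,i}-\sigma_{\star,i}}_{C^2(I)}\le Kq^n$.

Each $x_0\in\cO_0$ has an address $(i_k)$, defined by
$x_k=\sigma_{k,i_k}(x_{k+1})$ with $x_k\in\cO_k$. Let $x_k^\star$ be the
corresponding points for $f_\star$. Then $h(x_0)=x_0^\star$ is an increasing
conjugacy, and $\abs{x_k-x_k^\star}\le Kq^k$. So the product
\[
h_1(x_0)=\prod_{k\ge0}
\frac{D\sigma_{\star,i_k}(x^\star_{k+1})}{D\sigma_{k,i_k}(x_{k+1})}
\]
converges, its $k$th factor being $\exp O(q^k)$.

Suppose that the addresses of $x_0$ and $y_0$ first differ at place $n$. The
quotient $(h(x_0)-h(y_0))/(x_0-y_0)$ is the product of
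$(x_n^\star-y_n^\star)/(x_n-y_n)=\exp O(q^n)$ and the first $n$ factors
above, with derivatives replaced by difference quotients. This replacement
changes the logarithm of the $k$th factor by $O(\min\{q^k,q^{n-k}\})$. Hence
\[
\frac{h(x_0)-h(y_0)}{x_0-y_0}=h_1(x_0)\exp O(q^{n/2}).
\]
Since $\abs{x_0-y_0}\ge(\lambda_{\min}/3)^n/K$, we have
$q^{n/2}\le K\abs{x_0-y_0}^\eta$ for some $\eta=\eta(\alpha)>0$. By Whitney's
extension theorem $h$ has a $C^{1+\eta}$ extension with derivative $h_1>0$ on
$\cO_0$. Changing it in finitely many gaps makes it a diffeomorphism.
\end{proof}

\section{The unstable direction}\label{unstable}

In this section we prove the Hyperbolicity and Universality Theorems.

Let $\Omega(\rho)$ be the complex $\rho$--neighborhood of $I$. Choose $\rho$
so small that $\sigma_{\star,0}$ and $\sigma_{\star,1}$ are holomorphic on
$\Omega(2\rho)\Subset\Omega_0$, with derivatives of modulus at most
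$\frac12$. Let $\B$ be the Banach space of bounded holomorphic functions on
$\Omega(\rho)$ which are real on $I$ and vanish at~$1$. For $U\in\B$ near
$U_\star$, define $\lambda$ by $U(-\lambda)=1$ and $\R U$ by \eqref{RU}. Then
$\R$ is analytic near $U_\star$, even as a map into the bounded holomorphic
functions on $\Omega(\frac32\rho)$. Hence $A=D\R(U_\star)$ is a compact
operator on~$\B$.

Each $V\in\B$ induces a variation of $(\lambda_\star,\nu_\star)$, which
defines seminorms $N(V)$ and $E(V)$. If $N(V)=0$, then $V$ is a multiple of
$U_\star$. Since $E(U_\star)>0$, the two seminorms vanish together only at
$V=0$.

\begin{proof}[Proof of the Hyperbolicity Theorem]
By the Cone Lemma,
\[
N(AV)\le q\max\{N(V),E(V)\},\qquad E(V)\le q\max\{N(V),E(AV)\}.
\]
These inequalities extend to the complexification of $\B$, by taking real
parts of unimodular multiples of~$V$. The cone $\{E>N\}$ is invariant under
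$A$, and in it $E$ grows by a factor of at least $1/q$. So an eigenvalue
$\mu$ has $\abs\mu\ge1/q$ if its eigenvector lies in the cone, and
$\abs\mu\le q$ otherwise.

Let $X$ be the spectral subspace of the eigenvalues with $\abs\mu\ge1/q$. It
is finite-dimensional, and it is nonzero because $U_\star$ lies in the cone.
If $V\in X$ is outside the cone, then so are its preimages $A^{-k}V\in X$.
Then $E(V)\le N(V)\le q^kN(A^{-k}V)\to0$, so $V=0$. Thus the linear
functional $\dot\lambda$ is injective on $X$, and $\dim X=1$.

For the eigenvector spanning $X$ we have
$\abs J\le0.61E\le3.5\kappa\abs{\dot\lambda}$. By Lemma~\ref{backward} its
eigenvalue is $\delta=\dot\lambda'/\dot\lambda\ge(G-3.5\kappa)/H>1$.
\end{proof}

\begin{proof}[Proof of the Universality Theorem]
Let $a_n=1+\lambda_0^n$ for $n\le\infty$, with the orbits of
Proposition~\ref{cascade}. The map at $a_n$ is $n$ times renormalizable, and
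$\lambda_n^n=0$ means that its critical point has period $2^{n+1}$. The
asymptotics follow by the usual inclination argument (cf.\ \cite{CEL80}),
which we include.

Let $e$ span $X$, and let $V\mapsto\pi(V)e$ be the spectral projection onto
$X$. The kernel of $\pi$ is disjoint from the cone, so \eqref{cones} gives
$E\le qN$ on it. Since $E(e)>N(e)$, it follows that
\begin{equation}\label{pi}
E(V)-qN(V)\le K\abs{\pi(V)},\qquad
\abs{\pi(V)}\le K\max\{E(V),N(V)\}
\end{equation}
for all $V\in\B$. Choose an equivalent norm on $\B$ for which
$\norm{AV}\le q_1\norm V+K\abs{\pi(V)}$, with $q_1<1$.

Let $V_k=U_k^n-U_k^\infty$, and let $N_k$ and $E_k$ be the distances between
these two orbits. They satisfy \eqref{shadow}, and $E_k$ increases with $k$.
Moreover $E_n\ge5.7\kappa\lambda_{\min}$. Integrating Lemma~\ref{backward} as
in the Cone Lemma gives $E_{k+1}\le KE_k$.

On $I$, both $U_k^n$ and $U_k^\infty$ lie within $K(q^k+q^{n-k})$ of
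$U_\star$, and all these functions are locally bounded on $\Omega_0$. By the
two constants theorem, their distance to $U_\star$ in $\B$ is at most $Kd_k$,
where $d_k=\vartheta^k+\vartheta^{n-k}$ for some $\vartheta<1$. Fix a large
$m$. For $m\le k\le n-m$ we then have
\[
V_{k+1}=AV_k,\qquad E(V_k)=E_k,\qquad N(V_k)=N_k,
\]
each up to an error $O(d_k\norm{V_k})$.

By the second inequality of \eqref{pi},
$\norm{V_{k+1}}\le q_2\norm{V_k}+KE_k$ with $q_2<1$. The $m$th
renormalization of $1-a\abs x^\alpha$ depends analytically on $a$ near
$a_\infty$, so $\norm{V_m}\le KE_0$ for large $n$. Hence
$\norm{V_k}\le KE_k$ for $m\le k\le n-m$. The first inequality of \eqref{pi}
now gives $E_k\le K\abs{\pi(V_k)}$ for $M\le k\le n-M$, provided that $M$ is
large. In this range $\pi(V_{k+1})=\delta\,\pi(V_k)(1+O(d_k))$, and therefore
\[
\pi(V_{n-M})=\delta^{n-2M}\pi(V_M)\big(1+O(\vartheta^M)\big),
\]
uniformly in $n$.

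Keep $M$ fixed and let $n\to\infty$. The quotient $\pi(V_M)/(a_n-a_\infty)$
converges, by analytic dependence on $a$. Its limit is nonzero, since
$\abs{\pi(V_M)}\ge E_0/K$. The finite orbits all end with $\lambda=0$, so
Lemma~\ref{dichotomy}, applied to their final segments, shows that
$U^n_{n-M}$ converges. Hence $\pi(V_{n-M})$ converges. Its limit is nonzero
as well, since $E_{n-M}\ge K^{-M}E_n$. Thus, for every large $M$, all limit
points of $\delta^n(a_\infty-a_n)$ have the form $c_M(1+O(\vartheta^M))$ with
$c_M\ne0$. Letting $M\to\infty$ finishes the proof.
\end{proof}

\appendix

\section{Collected results}

The following inequalities are forms of the Koebe principle. The notation is
that of \S\ref{prelim}.

\begin{lemma}\label{koebe}
Let $U$ be a decreasing $C^3$--diffeomorphism of an interval containing $1$,
with $U(1)=0$ and $s\ge0$. Then $\nu$ is nonincreasing, and for $y<z$
\begin{equation}\label{K1}
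\frac{p(y)}{U(y)-U(z)}\le\frac1{z-y}+\frac{\nu(y)}2 .
\end{equation}
If the interval is $(-A,B)$, then
\begin{gather}
\nu(y)\le\frac2{A+y},\label{K2}\\
\frac{U(z)}{U(y)}\le\frac{(1-z)(1-Ty)}{(1-y)(1-Tz)}
\qquad\text{for } y<z<1,\quad 1/B\le T<1 .\label{K3}
\end{gather}
If $U$ is convex on $[y,1]$, then \eqref{K3} holds with $T=0$.
\end{lemma}

\begin{proof}
We have $D\nu=-s-\frac12\nu^2\le0$. The function $v=p^{-1/2}$ is positive,
with $Dv=\frac12\nu v$ and $D^2v=-\frac12sv\le0$. So
$0<v(x)\le v(y)(1+\frac12\nu(y)(x-y))$ for all $x$. Letting $x\to-A$ gives
\eqref{K2}, and integrating $v^{-2}$ over $[y,z]$ gives \eqref{K1}.

Concavity also shows that $v(x)/(B-x)$ is nondecreasing. This means that $U$
is a convex function of $\xi=(1-x)/(1-x/B)$, and it vanishes at $\xi=0$.
Hence \eqref{K3} holds for $T=1/B$, and its right-hand side increases
with~$T$. For convex $U$ use $\xi=1-x$.
\end{proof}

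The last result is quoted from the literature. It combines the absence of
wandering intervals with Sullivan's real bounds \cite{S92}. See
\cite[Chapter~IV and \S VI.2]{dMvS93}, and \cite{vSV04} for critical points
of arbitrary order $\alpha>1$. Note that $F$ conjugates $f|_{I_0}$ to
$w\mapsto\abs{F(w)}^\alpha$, which has the form required there.

\begin{realbounds}
Let $f$ be infinitely renormalizable. Then $f$ has no wandering intervals.
The compositions
$\sigma_{0,i_0}\circ\dots\circ\sigma_{n-1,i_{n-1}}:I_n\to I_0$ have
distortion bounded independently of $n$ and of the $i_k$, and the lengths of
their images tend to zero uniformly as $n\to\infty$.
\end{realbounds}

\begin{remark}
These images are the $2^n$ disjoint intervals of the $n$th renormalization
cycle. Up to scaling, the compositions are the inverses of the first-entry
maps of these intervals into the central one.
\end{remark}

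\end{document}
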